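\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\title{Scalar-flat K\"ahler Surfaces with ALF Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

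\begin{abstract}
We prove a Torelli theorem for scalar-flat K\"ahler surfaces with an ALF end, assuming no symmetry. Each of them is an iterated blow-up of a unique ALF hyperk\"ahler instanton, and is determined by the instanton, the blow-up and the K\"ahler class. Conversely, on a blow-up of Fano type we construct such a metric in every K\"ahler class, however large the exceptional curves are. Existence and uniqueness extend to resolutions of finite quotients of instantons. An example shows that existence can fail without the Fano type hypothesis.
\end{abstract}

\section{Introduction}

Let $M$ be a complete non-compact scalar-flat K\"ahler surface. When $M$ is toric, Donaldson's ansatz \cite{Don} makes the equation linear. In this way Abreu and Sena-Dias \cite{AS} found metrics with ALE ends and with ends of Taub-NUT type on toric resolutions of $\C^2/\Gamma$, and Feng \cite{Fen} added cusps along toric divisors. Uniqueness among toric metrics is studied in \cite{SD}, \cite{Web} and \cite{Fen}.

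Without symmetry, much is known about ALE ends. Hein and LeBrun \cite{HL} showed that asymptotically Euclidean K\"ahler surfaces are blow-ups of $\C^2$, Han and Viaclovsky \cite{HV} developed an existence and compactness theory, and Yao \cite{Yao} proved uniqueness in each K\"ahler class. For asymptotically locally flat (ALF) ends, such as that of the Taub-NUT metric, the hyperk\"ahler examples were classified by Minerbe \cite{Min2} and Chen--Chen \cite{CC}. They are $\R^3\times S^1$, the multi-Taub-NUT spaces and the $D_k$ instantons. In this article we treat scalar-flat K\"ahler metrics with ALF ends (Definition~\ref{def:ALF}).

By an \emph{instanton} we mean an ALF hyperk\"ahler $4$-manifold with one of its complex structures chosen. An \emph{instanton quotient} $(Y,\om_Y)$ is the quotient of an instanton by a finite, possibly trivial, group of holomorphic isometries that acts freely outside a finite set and preserves the model metric on the end.

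\begin{definition}\label{def:data}
A \emph{polarized resolution} $(Y,\om_Y,\pi,\kappa)$ consists of an instanton quotient, a proper bimeromorphic map $\pi:M\to Y$ from a smooth surface, with exceptional curves $E_j$, and a class $\kappa=\pi^*[\om_Y]-\sum a_j[E_j]$, $a_j\in\R$, that is positive on every compact curve in $M$. A K\"ahler metric $\om$ on $M$ \emph{belongs to} it if $[\om]=\kappa$ and, away from the $E_j$,
\[
\om=\pi^*\om_Y+dd^cu,\qquad u=cr+O(r^{1-\sigma})\ \text{ at infinity},
\]
for some $c\in\R$ and $\sigma>0$. Here $r$ is the radius function, and the bound may be differentiated.
\end{definition}

\begin{thm}[Theorem~\ref{thm:structure} + Theorem~\ref{thm:unique}]\label{main1}
\leavevmode
\begin{itemize}
\item Every scalar-flat K\"ahler ALF surface belongs to exactly one polarized resolution of an instanton.
\item At most one scalar-flat K\"ahler metric belongs to any given polarized resolution of an instanton quotient.
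\end{itemize}
\end{thm}

We say that $M$ is of \emph{Fano type} if there is an effective real divisor $B$, supported on the compact curves, such that $(M,B)$ is klt and $-(K_M+B)$ is non-negative on every compact curve.

\begin{thm}[Theorem~\ref{thm:exist}]\label{main2}
Let $(Y,\om_Y,\pi,\kappa)$ be a polarized resolution with $M$ of Fano type. Then a scalar-flat K\"ahler metric belongs to it.
\end{thm}

The hypothesis does not involve $\kappa$, and it can be checked on each connected component of the union of the compact curves. It holds with $B=0$ if the curves have self-intersection $-1$ or $-2$. It also holds for every chain of curves $C_j$. Indeed, if $C_j$ has $n_j$ neighbours, let $Z$ be the effective divisor with $Z\cdot C_j=n_j-2$, and take $B=\sum C_j-\delta Z$ with $\delta>0$ small.

\begin{cor}
\leavevmode
\begin{enumerate}[(i)]
\item Let $p_1,\dots,p_m$ be distinct points of an instanton, lying on no compact curve. The blow-up at these points carries scalar-flat K\"ahler ALF metrics for which the exceptional curves have any prescribed positive areas.
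\item The $4$-manifolds that carry scalar-flat K\"ahler ALF metrics are exactly the manifolds $Y\#m\overline{\C\mathbb P}{}^2$, with $Y$ an instanton and $m\ge0$.
\item A scalar-flat K\"ahler ALF surface without $(-1)$-curves is hyperk\"ahler.
\end{enumerate}
\end{cor}

If $Y=\C^2/\Gamma$ carries the Taub-NUT metric and $M$ is a toric resolution, uniqueness forces our metric to be toric. By \cite{SD} it is then one of the metrics of \cite{AS}. So these metrics remain unique when the symmetry assumption is dropped.

Metrics on blow-ups have been constructed before by LeBrun's ansatz \cite{LeB}, which needs a circle action, and by gluing as in \cite{KS} and \cite{AP}, which needs small exceptional curves. We use an a priori estimate instead. The difficulty is that the potentials grow linearly and the end collapses, so the estimates of Chen--Cheng \cite{ChCh} apply only once we know where the asymptotic region begins. We locate it with a Monge--Amp\`ere estimate adapted to the collapsed geometry (Lemma~\ref{lem:MA}). A degree count then gives existence and uniqueness together.

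We do not treat cusps, or the generalized and exceptional Taub-NUT ends of \cite{Fen}. Also, Example~\ref{ex} shows that some polarized resolutions carry no scalar-flat metric, and we leave the following open.

\begin{question}
If $M$ is not of Fano type, which classes $\kappa$ occur?
\end{question}

\paragraph{Outline of the article.} Section~\ref{s:prelim} collects the linear analysis and complex geometry of ALF ends. Section~\ref{s:constr} contains the a priori estimate and the proof of Theorem~\ref{main2}. Section~\ref{s:class} contains the proof of Theorem~\ref{main1} and the example. The Appendix gives the versions of the Chen--Cheng estimates that we use.

\section{Preliminaries}\label{s:prelim}

We write $dd^c=\sqrt{-1}\partial\bar\partial$ and $\Delta_\om=\tr_\om dd^c$, which is half the Riemannian Laplacian. Constants $C,c>0$ in estimates may change from line to line.

Let $N$ be a principal circle bundle over the complement of a ball in $\R^3$. Let $\theta$ be a connection form whose curvature is a constant multiple of the area form of the unit sphere. The \emph{model metric} is $g_\infty=|dx|^2+\theta^2$, and $r=|x|$.

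\begin{definition}\label{def:ALF}
A complete $4$-manifold $(M,g)$ is \emph{ALF} if the complement of a compact set is diffeomorphic to $N$ (cyclic type) or to its quotient by an involution $(x,\theta)\mapsto(-x,-\theta)$ (dihedral type), and for some $\tau>1/2$ we have $|\nabla^j(g-g_\infty)|\le C_jr^{-\tau-j}$ for all $j$.
\end{definition}

We may lower $\tau$ and the exponent $\sigma$ of Definition~\ref{def:data}, so we assume throughout that
\[
0<\sigma<\tfrac12,\qquad \tau=\tfrac12(1+\sigma).
\]
Extend $r$ to a smooth function $r\ge1$ on $M$ and put $B_R=\{r<R\}$. Fix a smooth function $\chi_R=\chi(r/R)$ that vanishes on $B_R$ and equals $1$ outside $B_{2R}$. Around a point $p$ of the end, take the ball of radius $r(p)/10$ in the local cover that unwraps the circle, and rescale it by $1/r(p)$. These \emph{rescaled charts} converge smoothly to a flat ball. The space $C^{k,\alpha}_\delta$ consists of the functions $f$ for which $r^{-\delta}f$ is bounded in $C^{k,\alpha}$ on the rescaled charts and on the remaining compact set. A bound written with $O(\cdot)$ includes the corresponding bounds on derivatives.

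The function $r$ differs from the distance to a base point by at most $Cr^{1-\tau}$. By interpolation, Definition~\ref{def:data} therefore does not depend on the chart at infinity.

\begin{lem}\label{lem:lin}
The Laplacian $\Delta:C^{k+2,\alpha}_\delta\to C^{k,\alpha}_{\delta-2}$ is onto for every non-integer $\delta>-1$. Moreover:
\begin{enumerate}[(a)]
\item for $-1<\delta<0$ it is an isomorphism;
\item for $0<\delta<1$ its kernel consists of the constants;
\item for $-1-\tau<\delta<-1$ it is an isomorphism from $\R r^{-1}\oplus C^{k+2,\alpha}_\delta$ to $C^{k,\alpha}_{\delta-2}$.
\end{enumerate}
\end{lem}

This is standard; see \cite{Min1}, the appendix of \cite{BM}, and \cite[\S2]{KO}. The model Laplacian is that of $\R^3$ on functions constant along the fibres, and it has a spectral gap on functions with zero fibre average. So the index is $0$ on $(-1,0)$ and jumps as on $\R^3$, and the maximum principle gives the rest. The lemma holds equally when the end is a quotient of $N$ by a finite group of isometries, and for K\"ahler metrics whose coefficients are only of class $C^{k,\alpha}$.

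Now let $(M,\om)$ be K\"ahler, with an ALF end or such a quotient end. The coframe $(dx_1,dx_2,dx_3,\theta)$ is parallel up to $O(r^{-1-\tau})$. So, after an orthogonal change of $x$, the forms $d\zeta$ and $dx_3+\sqrt{-1}\theta$ are of type $(1,0)$ up to $O(r^{-\tau})$, where $\zeta=x_1+\sqrt{-1}x_2$. Put
\[
\cP=(\R r\oplus C^{4,\alpha}_{1-\sigma})/\R,\qquad \cF=\R r^{-1}\oplus C^{2,\alpha}_{-1-\sigma}.
\]
Since $\Delta_\om r=r^{-1}+O(r^{-1-\tau})$, the map $\Delta_\om:\cP\to\cF$ is an isomorphism.

\begin{lem}\label{lem:chart}
The map $\vp\mapsto\log\big((\om+dd^c\vp)^2/\om^2\big)$ is a diffeomorphism from $\{\vp\in\cP:\om+dd^c\vp>0\}$ onto an open set $\cU\subset\cF$. The coefficient of $r^{-1}$ in the image is that of $r$ in $\vp$.
\end{lem}

\begin{proof}
The derivative is a Laplacian, hence invertible. If $\vp,\vp'$ have the same image, then $\vp-\vp'\in C^{4,\alpha}_{1-\sigma}$ is harmonic for the average of the two metrics. So it is constant.
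\end{proof}

For $a>1$, the form $dd^cr^a$ is comparable to $r^{a-2}\om$ near infinity. So $M$ is $1$-convex. It has finitely many compact curves, their intersection matrix is negative definite, and contracting them gives a normal Stein surface $\widehat M$. For $a=5/4$ and $a=2$, fix a function $\Phi_a\ge0$ on $M$ that is pulled back from a smooth strictly plurisubharmonic (psh) function on $\widehat M$ and is an increasing affine function of $r^a$ near infinity.

We use the following standard fact. Let $\eta$ be a closed real $(1,1)$-form with positive integral on every compact curve. Then $\eta+dd^cv>0$ near these curves for some $v\in C_c^\infty(M)$. If also $\eta\ge0$ outside a compact set, it follows that
\begin{equation}\label{eq:pos}
\eta+dd^c(v+C\Phi_{5/4})>0\quad\text{on $M$, for large $C$.}
\end{equation}

\begin{lem}\label{lem:forms}
On an ALF K\"ahler surface, a closed holomorphic $1$-form $\gamma$, defined near infinity and satisfying $\gamma=O(r^{-\delta})$ with $0<\delta<1$, is zero.
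\end{lem}

\begin{proof}
The first real homology of the end is generated by the fibre, which has bounded length. So $\gamma=df$ with $f=O(r^{1-\delta})$ holomorphic. By Hartogs' theorem on $\widehat M$, $f$ extends to $M$. It is constant by Lemma~\ref{lem:lin}(b).
\end{proof}

The next lemma is known from \cite{Min2} and \cite{CC}. We include a proof for our decay rate.

\begin{lem}\label{lem:z}
An instanton quotient carries a holomorphic function $z=\zeta^k+O(r^{k-\tau})$ for some $k\ge1$.
\end{lem}

\begin{proof}
Multiplying the translates under the group reduces us to an instanton. Take $k=1$ in the cyclic case and $k=2$ in the dihedral case. Lemma~\ref{lem:lin} gives a harmonic $z$ of this form. As $\Ric=0$, the form $\bar\partial z=O(r^{k-1-\tau})$ satisfies $\nabla^*\nabla\bar\partial z=0$. By the maximum principle it suffices to show that it decays, which is clear if $k=1$.

If $k=2$, its components in the coframe on $N$ are odd under the involution and have Laplacian $O(r^{-2-\sigma})$. Cut them off and apply Lemma~\ref{lem:lin}(a),(b) on $N$ filled in by a disc bundle. Each component is a constant plus $O(r^{-\sigma})$, and the constant vanishes by oddness.
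\end{proof}

Finally, fix a polarized resolution. Subtract from $\pi^*\om_Y$ the $dd^c$ of cut-off local potentials at the orbifold points, and a combination of compactly supported curvature forms of the $\mathcal O(E_j)$. This gives a smooth form $\eta\in\kappa$ equal to $\pi^*\om_Y$ near infinity. With $v$ and $C$ as in \eqref{eq:pos}, set
\[
\om_0=\eta+dd^c\big(v+C(1-\chi_R)\Phi_{5/4}\big).
\]
This is K\"ahler for large $R$, because the cut-off costs $O(R^{-3/4})$. It equals $\pi^*\om_Y$ outside a compact set.

The metrics belonging to the polarized resolution are the $\om=\om_0+dd^c\vp$ with $\vp$ smooth on $M$ and $\vp=cr+O(r^{1-\sigma})$. To see the smoothness, use local potentials of the positive currents $\pi_*\om$ and $\pi_*\om_0$. They show that $dd^c\vp=\om-\om_0+\sum b_j[E_j]$ on $M$. Since $[\om]=[\om_0]$, negative definiteness gives $b_j=0$.

\section{Construction of scalar-flat K\"ahler metrics}\label{s:constr}

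\begin{thm}\label{thm:exist}
If $M$ is of Fano type, exactly one scalar-flat K\"ahler metric belongs to $(Y,\om_Y,\pi,\kappa)$.
\end{thm}

The form $\rho=\Ric(\om_0)$ has compact support. For $t\in[0,1]$ and $\vp\in\cP$, consider
\begin{equation}\label{eq:path}
\om=\om_0+dd^c\vp>0,\qquad \om^2=e^F\om_0^2,\qquad \Delta_\om F=t\tr_\om\rho .
\end{equation}
At $t=1$ this says that $\om$ is scalar-flat. Solutions are smooth, with weighted bounds on all derivatives, by Schauder theory.

\begin{prop}\label{prop:apriori}
If $M$ is of Fano type, the pairs $(t,F)$ arising from solutions of \eqref{eq:path} form a compact subset of $[0,1]\times\cU$.
\end{prop}

\subsection{A Monge--Amp\`ere estimate on large balls}

Let $S$ be large and let $f$ be a positive measure on $B_S$ with bounded density. On $\widehat M$ its density lies in $L^p$ for some $p>1$. By \cite[Theorem A]{GGZ}, the Dirichlet problem with such a density on a strongly pseudoconvex domain in a normal Stein space has a continuous psh solution. So there is a psh function $u_f$ on $B_S$, continuous up to the boundary, with
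\[
(dd^cu_f)^2=f,\qquad u_f|_{\partial B_S}=0 .
\]
By the mixed Monge--Amp\`ere inequality \cite{Din}, every K\"ahler form $\om$ satisfies
\begin{equation}\label{eq:mixed}
dd^cu_f\wedge\om\ge(f/\om^2)^{1/2}\,\om^2 .
\end{equation}

\begin{lem}\label{lem:MA}
Fix $C_0$ and a measure $\mu$ on $M$ whose density with respect to $\om_0^2$ is bounded near infinity and locally in $L^p$, with $p>1$. Suppose that $f\le e^H\mu$ for a function $H\ge0$, and that $f\le \exp(C_0S^{5/4})\,\mu$. Then
\[
\|u_f\|_\infty\le C\,I^{1/2}S^{5/8},\qquad I=1+\int(1+H)f,
\]
where $C$ is independent of $S$, $f$ and $H$.
\end{lem}

\begin{proof}
We slice along the fibres $\Sigma_w=\{z=w\}$ of the function in Lemma~\ref{lem:z}. The idea of slicing the energy comes from \cite{ACKPZ}, and the final iteration follows Ko\l odziej \cite{Kol}. Put $\beta=dd^c\Phi_2$ and $\nu=\sqrt{-1}dz\wedge d\bar z\wedge\beta$.

\emph{Step 1: geometry of the fibres.} On a compact set, $\nu/\om_0^2$ is locally comparable to a non-zero sum of squared moduli of holomorphic functions. On the end it is comparable to $|dz|^2$. On rescaled charts the functions $z/r(p)^k$ subconverge to non-constant limits. So small negative powers of their gradients are uniformly integrable. Hence $\int_{B_S}(\om_0^2/\nu)^c\om_0^2\le S^C$, and H\"older's inequality gives
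\begin{equation}\label{eq:munu}
\mu(E)\le S^C\nu(E)^c\qquad\text{for Borel sets }E\subset B_S .
\end{equation}

On $B_S$ we have $|z|\le CS^k$. For $|w|\le CS^k$, the Poincar\'e--Lelong formula and the same compactness give
\begin{equation}\label{eq:area}
2\pi\Area_\beta(\Sigma_w\cap B_S)\le-\int\log\big|S^{-k}(z-w)\big|^2dd^c\chi_S\wedge\beta\le CS^{-2}\Vol(B_{2S})\le CS .
\end{equation}

A closed curve of small $\beta$-length $L$ lies in a chart of fixed size on the end, or in one of finitely many charts embedding $\widehat M$ in a Euclidean space. Coning it off there shows that the integral of $d^c\Phi_2$ along it is at most $CL^2$. By Stokes' theorem, a relatively compact domain in a regular fibre, of area $\alpha$ and boundary length $L$, therefore satisfies $L^2\ge c\min(\alpha,1)$. Let $v\ge0$ have compact support in $\Sigma_w\cap B_S$, and let $\alpha(\lambda)$ be the area of $\{v>\lambda\}$. The coarea formula, the Cauchy--Schwarz inequality and \eqref{eq:area} give
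\begin{equation}\label{eq:MT}
\lambda^2\le C\int_{\Sigma_w}dv\wedge d^cv\ \int_{\alpha(\lambda)}^{CS}\frac{d\alpha}{\min(\alpha,1)}
\le C\Big(S+\log^+\frac1{\alpha(\lambda)}\Big)\int_{\Sigma_w}dv\wedge d^cv .
\end{equation}

\emph{Step 2: energy on the fibres.} Write $u=u_f$. For $s>0$ put
\[
m(s)=\int_{\{u<-s\}}f,\qquad e(w)=\int_{\Sigma_w\cap\{u<-s\}}du\wedge d^cu .
\]
Let $\gamma:\R\to[0,1]$ be smooth, non-increasing and zero on $[-s,\infty)$, and let $P$ be its primitive with $P(0)=0$. For any smooth function $\xi\ge0$ of $z$, integration by parts gives
\[
\int\gamma(u)\,du\wedge d^cu\wedge dd^c\xi=-\int P(u)\,dd^cu\wedge dd^c\xi=-\int\xi\,dd^cP(u)\wedge dd^cu\ge-\int\xi\,\gamma(u)f ,
\]
where the inequality uses $\gamma'\le0$. Take for $\xi$ a smooth average in $w$ of the functions $\log(CS^k/|z-w|)$, and let $\gamma$ increase to the indicator of $(-\infty,-s)$. For almost every $w$ with $|w|\le CS^k$, we get
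\[
e(w)\le C\int_{\{u<-s\}}\log\frac{CS^k}{|z-w|}\,f .
\]
By Jensen's inequality, the integral of $\exp(c\,e(w)/m(s))$ over this disc is at most $S^C$.

Let $q\ge\log S$ and let $C'$ be a large constant. Outside a set of $w$ of measure $e^{-C'q}$ we then have $e(w)\le Cm(s)q$. On these fibres apply \eqref{eq:MT} to $v=(-u-s)_+$, and on the others use \eqref{eq:area}. Integration in $w$ gives
\begin{equation}\label{eq:slice}
\nu(\{u<-s-\lambda\})\le e^{-q}\qquad\text{if }\lambda^2\ge Cm(s)\,q(q+S).
\end{equation}

\emph{Step 3: iteration.} Let $C_1$ be large. If $\nu(E)\le e^{-q}$ with $q\ge q_0:=C_1\log S$, then $\mu(E)\le e^{-cq}$ by \eqref{eq:munu}. Splitting $E$ according to whether $H>cq/2$ gives $f(E)\le CI/q$. If $q\ge C_1S^{5/4}$, the second hypothesis gives the better bound $f(E)\le e^{-cq/2}$.

Put $q_j=2^jq_0$. By \eqref{eq:slice} we can choose levels $s_j$ with $\nu(\{u<-s_j\})\le e^{-q_j}$ and
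\[
s_0\le1+C(Iq_0S)^{1/2},\qquad 0\le s_{j+1}-s_j\le C\big(m(s_j)\,q_j(q_j+S)\big)^{1/2}.
\]
The increments with $q_j<C_1S^{5/4}$ are at most $CI^{1/2}(q_j+S)^{1/2}$, so they sum to at most $CI^{1/2}S^{5/8}$. The remaining increments have bounded sum. The open set $\{u<-\lim s_j\}$ has $\nu$-measure zero, hence is empty.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}

Write $K_M=\pi^*K_Y+D$ with $D=\sum d_jE_j$, and put $|D|=\sum|d_j|E_j$. The function $h=\log(\om_0^2/\pi^*\om_Y^2)$ has compact support and satisfies $dd^ch=-\rho-2\pi[D]$. Also $e^{-h}\in L^p_{\rm loc}$ for some $p>1$, since quotient singularities are klt.

There is an effective compact divisor that is negative on every compact curve. Adding a small multiple of it to $B$ makes $-(K_M+B)$ positive on these curves and keeps the pair klt. A large multiple of it dominates $|D|$. Apply \eqref{eq:pos} in these two cases. We get compactly supported functions $\psi,\psi'$ with logarithmic poles such that
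\begin{equation}\label{eq:psi}
\rho+dd^c(\psi+C\Phi_{5/4})\ge0,\qquad dd^c(\psi'+C\Phi_{5/4})\ge2\pi[|D|],
\end{equation}
and $e^{-\psi}\in L^p_{\rm loc}$ for some $p>1$. This integrability is our only use of the Fano type hypothesis. Fix $M_0=\overline B_{R_0}$ containing the compact curves and the supports of $\rho,h,\psi,\psi'$ in its interior.

Consider a solution of \eqref{eq:path}. All constants below are independent of the solution and of $t$. Unmarked norms refer to $\om_0$, whose Laplacian is $\Delta_0$. The function $G=F+th$ satisfies $dd^cG\wedge\om=-2\pi t[D]\wedge\om$. By Lemma~\ref{lem:lin} there is a function $H$, with logarithmic poles along $|D|$ and tending to $0$ at infinity, such that $dd^cH\wedge\om=-2\pi[|D|]\wedge\om$. The maximum principle gives $|G|\le H$. By Stokes' theorem,
\begin{equation}\label{eq:flux}
\int_{\{a<H<b\}}dH\wedge d^cH\wedge\om=2\pi(\kappa\cdot|D|)(b-a)\qquad(0\le a<b).
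\end{equation}

Call $R\ge R_0$ \emph{admissible} if
\begin{equation}\label{eq:adm}
r^{-1}|\nabla\vp|+|\nabla^2\vp|\le\ep_0(R/r)^\tau\quad\text{on }\{r\ge R\}.
\end{equation}
Here $\ep_0$ is fixed so small that \eqref{eq:adm} implies $\om_0/2\le\om\le2\om_0$ on this set. For each solution the admissible radii form a closed half-line. In Steps 1--3 we show that if $R$ is admissible and exceeds a uniform constant, then $R/2$ is admissible.

\medskip
\emph{Step 1: the exterior region.} On $\{r\ge R\}$ the function $F=G$ is harmonic. Lemma~\ref{lem:local} and Schauder estimates on rescaled charts extend \eqref{eq:adm} to all higher derivatives on $\{r\ge2R\}$, with constants $C_j$ in place of $\ep_0$.

For $r_1\ge2R$ let $\lambda$ be the minimum of $H$ on $\{r=r_1\}$. The function $\min(H,\lambda)$ falls from $\lambda$ to $0$ on $\{r\ge r_1\}$, so its Dirichlet energy is at least $c\lambda^2r_1$. By \eqref{eq:flux} this energy is at most $C\lambda$. Harnack's inequality now gives
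\begin{equation}\label{eq:Hext}
|F|\le H\le C/r\quad\text{on }\{r\ge2R\}.
\end{equation}
It follows that $\Delta_0(\chi_{3R}F)=O(R^\tau r^{-3-\tau})$. By Lemma~\ref{lem:lin}(c), on $\{r\ge6R\}$ we have
\begin{equation}\label{eq:Fext}
F=c_1r^{-1}+O(R^{\sigma'}r^{-1-\sigma'})\quad\text{for each }\sigma'\in(0,\tau),
\end{equation}
and $|c_1|\le C$ by \eqref{eq:Hext}. So $\vp_1=\vp-c_1r$ lies in $C^{4,\alpha}_{1-\sigma}$ and satisfies there
\[
\Delta_0\vp_1=-(dd^c\vp_1)^2/\om_0^2+O(R^\sigma r^{-1-\sigma}).
\]
Subtract from $\vp_1$ its value at a point with $r=6R$, and multiply by $\chi_{6R}$. This adds a term $O(1)$ supported in $\{6R\le r\le12R\}$. The quadratic term is $O((R/r)^{1+\sigma})$ by \eqref{eq:adm}, so Lemma~\ref{lem:lin}(b) gives $\nabla^2\vp_1=O((R/r)^{1+\sigma})$. The quadratic term is therefore $O((R/r)^{2+2\sigma})$. Now apply part (a) to it and to the cut-off term, and part (b) to the rest. After a suitable choice of the additive constant,
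\begin{equation}\label{eq:phiext}
\vp=c_1r+O\big(R^2(R/r)^{2\sigma}\big)+O(R^\sigma r^{1-\sigma})\quad\text{on }\{r\ge12R\}.
\end{equation}
In particular, the left side of \eqref{eq:adm} is at most $CR/r$ there. So there is a uniform $L$ such that \eqref{eq:adm} holds on $\{r\ge LR\}$ with $R/2$ in place of $R$.

\medskip
\emph{Step 2: the potential is small at scale $R$.} Put
\[
S=R^{65/64},\qquad\ep=S^{-1/4},\qquad A=\{H>2\ep\}\cup M_0 .
\]
For large $R$, \eqref{eq:Hext} gives $H\le\ep$ outside $B_{2R}$. By \eqref{eq:psi}, the functions $F+t(\psi+C\Phi_{5/4})$ and $H+\psi'+C\Phi_{5/4}$ are $\om$-subharmonic. Hence
\begin{equation}\label{eq:crude}
F\le CS^{5/4}-t\psi\ \text{ on }B_S,\qquad H\le CS^{5/4}\ \text{ on }B_S\setminus M_0 .
\end{equation}
Also $\om^2\le e^H(1+e^{-h})\om_0^2$. So Lemma~\ref{lem:MA} applies to $f=1_A\om^2$, with $\mu=(1+e^{-h}+e^{-\psi})\om_0^2$. Write $u=u_f$. By \eqref{eq:mixed} we have $dd^cu\wedge\om\ge1_A\om^2$.

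Approximate $(H-\ep)_+$ by smooth functions $\gamma(H)\ge0$, where $\gamma$ vanishes on $[0,\ep]$, is constant near $+\infty$, and has $\int|\gamma''|\le2$. By \eqref{eq:flux},
\[
\int\gamma(H)\,dd^cu\wedge\om=\int u\,\gamma''(H)\,dH\wedge d^cH\wedge\om\le C\|u\|_\infty .
\]
Thus $\int_A(H-\ep)_+\om^2\le C\|u\|_\infty$, and so $I\le C(1+\|u\|_\infty/\ep)$. Lemma~\ref{lem:MA} now reads $\|u\|_\infty^2\le CS^{5/4}(1+S^{1/4}\|u\|_\infty)$. Therefore
\[
\|u\|_\infty\le CS^{3/2}.
\]

We also need the $\om_0$-volume of $A$. Let $g=\min((H-\ep)_+,\ep)$, which is supported in $\overline B_{2R}$. Outside $M_0$ we have $|F|\le2\ep$ on the support of $dg$. Stokes' theorem and \eqref{eq:adm} give $\int_{B_{2R}}\om\wedge\om_0\le CR^3$. So, by \eqref{eq:flux},
\[
\int_{M\setminus M_0}|\nabla g|\,\om_0^2\le C\Big(\int dg\wedge d^cg\wedge\om\Big)^{1/2}\Big(\int_{B_{2R}}\om\wedge\om_0\Big)^{1/2}\le C\ep^{1/2}R^{3/2}.
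\]
Integration along radial lines gives $\int_A\om_0^2\le C+C\ep^{-1/2}R^{5/2}\le CS^{21/8}$. Let $u_0=u_f$ for $f=1_A\om_0^2$. Lemma~\ref{lem:MA}, with the zero function in place of $H$, gives $\|u_0\|_\infty\le CS^{31/16}$.

Outside $A$ we have $|F|\le2\ep$ and $dd^c\Phi_2\ge c\,\om_0$. Using \eqref{eq:mixed} on $A$, we find for large $C$ that
\[
\big(\om_0+dd^c(u+C\ep\Phi_2)\big)\wedge\om\ge\om^2,\qquad\big(\om+dd^c(u_0+C\ep\Phi_2)\big)\wedge\om_0\ge\om_0^2
\]
on $B_S$. That is, $u+C\ep\Phi_2-\vp$ is $\om$-subharmonic and $u_0+C\ep\Phi_2+\vp$ is $\om_0$-subharmonic. We have $\ep\Phi_2\le CS^{7/4}$ on $B_S$, and \eqref{eq:phiext} gives $|\vp|\le CR^{2-\sigma/32}$ on $\partial B_S$. With $\delta=\sigma/64$ and $R$ large, the maximum principle gives
\begin{equation}\label{eq:small}
|u|+|\vp|\le R^{2-\delta}\quad\text{on }B_S .
\end{equation}

\medskip
\emph{Step 3: $R/2$ is admissible.} We first bound $H$ pointwise. Let $x_0\in\R^3$ with $R/8\le|x_0|\le2R$, put $d=R^{1-\delta/4}$, and work in $V=\{|x-x_0|\le d\}\subset N$. On $\{H>2\ep\}$ we have $\Delta_\om u\ge2$, so $\Delta_\om(u-\vp)\ge\tr_\om\om_0$. Hence, for a small constant $c$, the function
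\[
v=u-\vp-R^{2-\delta}-c|x-x_0|^2
\]
is $\om$-subharmonic on $V\cap\{H>2\ep\}$. By \eqref{eq:small}, $v\le0$ on $V$ and $v\le-cd^2$ on $\partial V$. Let $b=\sup_V(H-2\ep)_+$. The maximum principle on $V\cap\{H>2\ep\}$ gives $H-2\ep+bv/(cd^2)\le0$ there. Over $x_0$ this yields
\[
(H-2\ep)_+\le CR^{-\delta/2}\,b .
\]
Start from \eqref{eq:crude} and iterate this inequality a number of times that depends only on $\delta$. We obtain $|F|\le H\le3\ep$ on $\{r\ge R/4\}$.

We now use a theorem of Cheng and Xu \cite[Theorem 1.4]{CX}. Let $w_0$ be smooth on the unit ball of $\C^n$, with bounded $C^3$ norm and with complex Hessian bounded below by a positive constant, and let $p<\infty$. If $w$ is continuous and psh, and both $\sup|w-w_0|$ and $\sup|\det w_{i\bar j}-1|$ are small enough, then $w$ is bounded in $W^{2,p}$ on the ball of radius $1/2$.

Consider rescaled charts centred in $\{R/2\le r\le LR\}$. As $R\to\infty$, the rescaled $\om_0$ has, in suitable holomorphic coordinates, a potential $w_0$ converging smoothly to the flat one. By \eqref{eq:small} and the bound on $F$, the theorem applies to $w_0+\vp/r(p)^2$. Lemma~\ref{lem:local} then bounds all derivatives on smaller balls. By \eqref{eq:small} and interpolation, $r^{-1}|\nabla\vp|+|\nabla^2\vp|$ tends to $0$ uniformly on $\{R/2\le r\le LR\}$ as $R\to\infty$. Together with Step 1, this shows that $R/2$ is admissible once $R$ is large.

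\medskip
\emph{Step 4: the interior.} By Step 3, one fixed large $R$ is admissible for all solutions. So $S$ is fixed, $\vp$ is bounded on $B_S$, and all its derivatives are bounded near $\partial B_S$. Choose $b$ with $-b\om_0\le\rho\le b\om_0$.

By \eqref{eq:crude}, the measure $f=(1+F_+)\om^2$ is dominated on $B_S$ by a fixed measure with density in some $L^p$, $p>1$. So $u_f$ is uniformly bounded, by Lemma~\ref{lem:MA}. By \eqref{eq:mixed},
\[
\Delta_\om(F-b\vp+u_f)\ge-2b+2(1+F_+)^{1/2},
\]
which is positive on $\{F>b^2\}$. The maximum principle gives $F\le C$. At an interior minimum of $F+(b+1)\vp$ we have $2e^{-F/2}\le\tr_\om\om_0\le2(b+1)$. Hence also $F\ge-C$.

Lemmas~\ref{lem:Lp} and~\ref{lem:local} now bound all derivatives of $\vp$ on $B_S$ and give $\om\ge c\,\om_0$. With Step 1, every sequence of solutions therefore subconverges locally smoothly to a solution in $\cP$. By \eqref{eq:Fext} with $\sigma'>\sigma$, the functions $F$ subconverge in $\cF$. \qed

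\subsection{The degree count}

\begin{lem}\label{lem:nondeg}
Let $\om$ be a scalar-flat K\"ahler metric belonging to any polarized resolution. For $\lambda\in[0,1]$, the operator
\[
L_\lambda=\Delta_\om^2+\lambda\langle\Ric(\om),dd^c\,\cdot\,\rangle_\om:\ \cP\to C^{0,\alpha}_{-3-\sigma}
\]
is an isomorphism.
\end{lem}

\begin{proof}
The operator $L_0$ is an isomorphism. Near infinity $\Ric(\om)=-dd^cF=O(r^{-3})$, so $L_\lambda-L_0$ is compact. It remains to prove injectivity.

Let $L_\lambda\vp=0$. The Ricci form is closed and primitive, so the second term of $L_\lambda\vp$ integrates to zero. The integral of the first term is a non-zero multiple of the coefficient of $r$ in $\vp$, so this coefficient vanishes. As $\Delta_\om^2\vp=O(r^{-4})$, Lemma~\ref{lem:lin} gives $\vp=O(r^{1-\sigma'})$ for any $\sigma'\in(\frac12,\tau)$.

The operator $L_1$ is the Lichnerowicz operator. We integrate $\vp L_\lambda\vp$ by parts; the boundary terms are $O(r^{1-2\sigma'})$. This gives
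\[
\int_M\big(\lambda|\bar\partial\nabla^{1,0}\vp|_\om^2+(1-\lambda)|\Delta_\om\vp|^2\big)\om^2=0 .
\]
If $\lambda<1$, then $\vp$ is harmonic, hence constant. If $\lambda=1$, then $Z=\nabla^{1,0}\vp=O(r^{-\sigma'})$ is holomorphic. Lift it to the end of the instanton, and let $\Omega$ be the parallel holomorphic $2$-form. The divergence of $Z$ with respect to $\Omega$ is holomorphic and decays. It vanishes by Lemma~\ref{lem:forms} applied to its differential. So $\iota_Z\Omega$ is closed, and it vanishes by the same lemma. Thus $Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
For $F\in\cU$ let $\om_F$ be the metric with $\om_F^2=e^F\om_0^2$ given by Lemma~\ref{lem:chart}. Define $\Psi(F)\in\cF$ by
\[
dd^c\Psi(F)\wedge\om_F=\rho\wedge\om_F .
\]
Then \eqref{eq:path} reads $F=t\Psi(F)$. By Lemma~\ref{lem:lin}(c), $\Psi$ is a smooth map into $\R r^{-1}\oplus C^{4,\alpha}_{-1-\sigma'}$ for $\sigma<\sigma'<\tau$. This space embeds compactly in $\cF$. By Proposition~\ref{prop:apriori}, the solutions for all $t$ lie in a bounded open set $\mathcal V$ with $\overline{\mathcal V}\subset\cU$ such that $\Psi$ is compact on $\overline{\mathcal V}$. The Leray--Schauder degree of $\mathrm{id}-t\Psi$ on $\mathcal V$ is independent of $t$, and it is $1$ at $t=0$.

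Let $F=\Psi(F)$ and $\om=\om_F$. Differentiating the definition of $\Psi$ in the direction $\dot F=\Delta_\om\dot\vp$ gives $dd^c(d\Psi(\dot F))\wedge\om=\Ric(\om)\wedge dd^c\dot\vp$. Since $\Ric(\om)$ is primitive, it follows that
\[
\Delta_\om\circ(\mathrm{id}-\lambda\,d\Psi)\circ\Delta_\om=L_\lambda .
\]
By Lemma~\ref{lem:nondeg}, $\mathrm{id}-\lambda\,d\Psi$ is invertible for all $\lambda\in[0,1]$. So every fixed point of $\Psi$ is isolated and has index $+1$. Hence there is exactly one. This holds for every small $\sigma$, which proves the theorem.
\end{proof}

\section{Classification of scalar-flat K\"ahler ALF surfaces}\label{s:class}

\begin{thm}\label{thm:structure}
A scalar-flat K\"ahler ALF surface $(M,\om)$ belongs to a polarized resolution of an instanton, and this polarized resolution is unique.
\end{thm}

\begin{proof}
As in the asymptotically Euclidean case \cite{HL}, the exceptional curves will be the zeros of a holomorphic volume form.

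\emph{Step 1: a holomorphic $2$-form.} Let $\Omega_0$ be the $(2,0)$-part of $d\zeta\wedge(dx_3+\sqrt{-1}\theta)$, multiplied by a cut-off function. It is also well defined in the dihedral case, and $\nabla^*\nabla\Omega_0=O(r^{-2-\tau})$. Solve Dirichlet problems on an exhaustion, using Kato's inequality and a scalar barrier from Lemma~\ref{lem:lin}(a). This gives a section $\Omega=\Omega_0+O(r^{-\tau})$ of $K_M$ with $\nabla^*\nabla\Omega=0$.

The scalar curvature and $W^+$ vanish, so $\nabla^*\nabla$ is the Hodge Laplacian on self-dual forms. Thus the $(1,0)$-form $\gamma=d^*\Omega=O(r^{-1-\tau})$ has anti-self-dual differential. Stokes' theorem gives $\int d\gamma\wedge d\bar\gamma=0$, so $d\gamma=0$. By Lemma~\ref{lem:forms}, $\gamma=0$. Hence $\Omega$ is closed and holomorphic.

\emph{Step 2: blowing down.} The zero divisor $D$ of $\Omega$ is compact. If $D\ne0$, then $D^2<0$, so some component $E$ has $K_M\cdot E<0$. Since $E^2<0$, it is a $(-1)$-curve. Contract it; the form $\Omega$ descends. After finitely many steps we reach $\pi:M\to Y$ with $\Omega$ nowhere zero on $Y$.

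Let $p$ be the image of an exceptional curve, and let $y$ be local coordinates at $p$. Near $p$ we have $\pi_*\om=dd^cv$ with $v$ psh. Here $v(p)=-\infty$, because the curves over $p$ have positive area. Replace $v$ by a regularized maximum of $v$ and $|y|^2-C$, with $C$ large. Doing this at each $p$ gives a K\"ahler form $\om_1$ on $Y$. It differs from $\pi_*\om$ by the $dd^c$ of a compactly supported function.

\emph{Step 3: the hyperk\"ahler metric.} Let $\mu$ be the constant multiple of $\Omega\wedge\bar\Omega$ for which $\log(\om_1^2/\mu)$ tends to $0$. This function is harmonic near infinity. By Lemma~\ref{lem:lin}(c) it equals $cr^{-1}+O(r^{-1-\sigma'})$, where $\sigma<\sigma'<\tau$. For large $R$, the form $\om_2=\om_1-c\,dd^c(\chi_Rr)$ is K\"ahler, and $f=\log(\om_2^2/\mu)=O(r^{-1-\sigma'})$. As $R'\to\infty$ we have $\chi_{R'}f\to0$ in $\cF$. So Lemma~\ref{lem:chart} gives a K\"ahler form $\om_3=\om_2+dd^cO(r^{1-\sigma})$ with $\om_3^2=\mu$ outside a compact set.

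We apply the theorem of Tian--Yau \cite{TY} in the form of \cite[Proposition 4.1]{Hei}. Its geometric hypotheses, a $C^{3,\alpha}$ quasi-atlas and the condition $\mathrm{SOB}(3)$, hold on an ALF surface. For a volume form that agrees with the given one outside a compact set, it provides a solution $v$ of $(\om_3+dd^cv)^2=\mu$ that is bounded in $C^4$. The Evans--Krylov and Schauder estimates on rescaled charts give $|\nabla^jv|\le C_jr^{-j}$. So $\om_Y=\om_3+dd^cv$ is ALF and hyperk\"ahler. By construction $\om$ belongs to $(Y,\om_Y,\pi,[\om])$.

\emph{Step 4: uniqueness.} An instanton has no $(-1)$-curves, so $Y$ must be the minimal resolution of $\widehat M$. Two choices of $\om_Y$ differ by $dd^c\vp$ outside a finite set. Pluriharmonic functions extend across points, so $\vp$ extends to an element of $\cP$. The logarithm of the ratio of the two volume forms is pluriharmonic and tends to $0$, so it vanishes. By Lemma~\ref{lem:chart}, $\vp$ is constant.
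\end{proof}

\begin{thm}\label{thm:unique}
At most one scalar-flat K\"ahler metric belongs to a polarized resolution.
\end{thm}

\begin{proof}
We deform to the Fano type case. Let $Y_0\to Y$ be the minimal resolution of the orbifold points. It is of Fano type, with $B=-K_{Y_0/Y}$. So is its blow-up at distinct points lying on no compact curve.

The surface $M$ is obtained from $Y_0$ by $m$ successive blow-ups. All such surfaces form a smooth family $M_s$ over a connected complex manifold, obtained by repeatedly blowing up diagonals \cite{Kle}. For a dense set of $s$, the centres are distinct points on no compact curve. Let $M=M_{s_0}$. For $s$ near $s_0$, identify $M_s$ with $M$ by diffeomorphisms that depend smoothly on $s$ and are the identity outside a fixed compact set.

The total transforms of the $m$ exceptional divisors are divisors on the total space of the family. Give their line bundles Hermitian metrics for which the canonical sections have norm $1$ outside that compact set. A combination of their curvature forms, added to the pull-back of a form on $Y_0$, gives a smooth family of closed $(1,1)$-forms $\eta_s$ on $M_s$. We choose it so that the metrics belonging to our polarized resolution are of the form $\eta_{s_0}+dd^c\vp$ with $\vp\in\cP$.

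Suppose $\vp\ne\vp'$ in $\cP$ both give scalar-flat metrics. The scalar curvature of $\eta_s+dd^c_s\vp$ is a smooth function of $(s,\vp)$ with values in $C^{0,\alpha}_{-3-\sigma}$. At either solution its derivative in $\vp$ is a non-zero multiple of $L_1$. By Lemma~\ref{lem:nondeg} and the implicit function theorem, every $M_s$ with $s$ near $s_0$ carries two distinct scalar-flat metrics belonging to one polarized resolution. For general $s$ this contradicts Theorem~\ref{thm:exist}.
\end{proof}

\begin{ex}\label{ex}
We give a polarized resolution with no scalar-flat metric. The obstruction is of Futaki type, and can also be read off from the Toda equation in LeBrun's ansatz \cite{LeB}.

Let $Y=\C^2$ with the Taub-NUT metric, and choose five lines through the origin. Blow up the origin, obtaining $E$. Blow up the five points where the lines meet $E$, obtaining curves $E_i$. Then blow up the five points where the lines meet the $E_i$, obtaining curves $C_i$. We have
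\[
E^2=-6,\qquad D=E+2\sum E_i+3\sum C_i .
\]
Choose $\kappa$ so that each $C_i$ has area $2\pi$, while $E$ and the $E_i$ have area $\ep$.

Suppose a scalar-flat metric $\om$ belongs to these data. By Theorem~\ref{thm:unique} it is invariant under the diagonal circle action. Let $Z$ be the Euler field. Let $m$ be its holomorphy potential, so that $Z=\nabla^{1,0}m$, normalized to vanish on $E$. On Taub-NUT the potential of $Z$ is comparable to $|\zeta|^2+r$ near infinity, and $m$ differs from it by at most $C(1+|\zeta|)$. So $m$ is proper and $m\ge0$.

Let $G=\log(\om^2/\pi^*\om_Y^2)$. The field $Z$ acts on the holomorphic volume form with weight $2$, so $\Delta_\om m=2+Z(G)$. Also $dd^cG\wedge\om=-2\pi[D]\wedge\om$. Integration by parts gives
\[
0<\int_{\{m<1\}}\Delta_\om m\,\frac{\om^2}2=2\Vol\{m<1\}-2\pi\int_D(1-m)_+\,\om .
\]

Now let $\ep\to0$. The action has weight $2$ along $C_i$, so $m$ pushes the area of $C_i$ forward to $\pi\,dm$. Hence the integral over $D$ tends to $15\pi/2$. The fixed points $E_i\cap C_i$ have weights $(-1,2)$. By the Duistermaat--Heckman formula, the volume tends to $2\pi^2(6-\frac52)=7\pi^2$. The right side therefore tends to $-\pi^2$. So no such metric exists for small $\ep$.
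\end{ex}

\section{Appendix: Higher order estimates}\label{s:app}

The two lemmas below are due to Chen and Cheng \cite[\S\S3, 4, 6]{ChCh}. We need them with the parameter $t$ and on domains with boundary, so we give the proofs. Let $\vp$ be a smooth local solution of \eqref{eq:path}, with $\rho=\Ric(\om_0)$ and $|\vp|+|F|\le C$. Put $T=\tr_{\om_0}\om$. Then $T\ge c$, and the eigenvalues of $\om$ with respect to $\om_0$ lie between $c/T$ and $T$. Constants may depend on bounds for $\om_0$ and its derivatives.

\begin{lem}\label{lem:Lp}
On a compact domain with smooth boundary, suppose all derivatives of $\vp$ are bounded near the boundary. Then $T$ is bounded in $L^p$ for every $p<\infty$.
\end{lem}

\begin{proof}
The Aubin--Yau inequality gives $\Delta_\om\log T\ge T^{-1}\Delta_0F-CT$. Let $p\ge1$, $a=p+1$ and $U=e^{-a(F+b\vp)}T$. For large $b$,
\[
\Delta_\om\log U\ge T^{-1}\Delta_0F+T-C .
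\]
Multiply by $U^p\om^2$ and integrate. All boundary terms below are bounded. The left side gives $-pJ$, where $J=\int U^p|\partial\log U|_\om^2\,\om^2$.

Put $X=(1-a)F-ab\vp$, so that $p\,\Delta_0F=-\Delta_0X-ab(T-2)$. The first term on the right gives
\begin{align*}
\int U^{p-1}e^X\Delta_0F\,\om_0^2&\ge\frac1p\int U^{p-1}e^X\big(|\partial X|^2+(p-1)\operatorname{Re}\langle\partial\log U,\partial X\rangle\big)\om_0^2-C\int U^p\om^2-C\\
&\ge-\frac{(p-1)^2}{4p}J-C\int U^p\om^2-C .
\end{align*}
Here we used $|\partial\log U|^2\le T|\partial\log U|^2_\om$. Hence $\int U^pT\om^2\le C\int U^p\om^2+C$. As $U$ is comparable to $T$, this bounds $T$ in $L^{p+1}$.
\end{proof}

\begin{lem}\label{lem:local}
If $T$ is bounded in $L^{33}$ on a coordinate ball, then on any smaller ball $\om\ge c\,\om_0$ and all derivatives of $\vp$ are bounded.
\end{lem}

\begin{proof}
Let $\Xi$ be the difference of the connections of $\om$ and $\om_0$, and let $W=e^{F/2}|\partial F|_\om^2$. We use Bochner's formula with $\Ric(\om)=\rho-dd^cF$. The weight $e^{F/2}$ cancels the term $F_{i\bar j}F_{\bar i}F_j$ and completes the square $|F_{ij}+\frac12F_iF_j|^2$. Since $|\partial\tr_\om\rho|_\om\le C(T^{3/2}+T|\Xi|_\om)$, we get
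\[
\Delta_\om W\ge c|dd^cF|_\om^2-CTW-C(T^{3/2}+T|\Xi|_\om)W^{1/2}.
\]
Yau's computation gives
\[
\Delta_\om T\ge cT^{-1}|\Xi|_\om^2-CT|dd^cF|_\om-CT^2 .
\]
So $Q=W+T$ satisfies $\Delta_\om Q\ge-CT^3Q$.

Let $p\ge2$, let $v=Q^{p/2}$ and let $\eta$ be a cut-off function. The Sobolev inequality in real dimension $4$ and H\"older's inequality give
\[
\|\eta v\|_{L^{12/5}}^2\le C\|\nabla(\eta v)\|_{L^{3/2}}^2\le C\|T\|_{L^3}\int|\partial(\eta v)|_\om^2\,\om^2\le Cp\,(1+\|\nabla\eta\|_\infty^2)\,\|T^3\|_{L^{11}}\|v\|^2_{L^{11/5}(\operatorname{supp}\eta)} .
\]
Moser iteration and the usual interpolation bound $Q$ on a smaller ball in terms of a local $L^1$ norm of $Q$. This norm is bounded: multiplying the equation for $F$ by $\eta^2F$ gives $\int\eta^2W\om^2\le C\int T\om^2$.

Thus $\om$ is uniformly equivalent to $\om_0$ and $F$ is uniformly Lipschitz. The $C^{2,\alpha}$ estimate for the complex Monge--Amp\`ere equation with bounded Laplacian and H\"older density \cite{Wan}, followed by Schauder estimates, finishes the proof.
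\end{proof}

\end{document}
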